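\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Eis}{\mathcal{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[The error exponent for counting in $\SL_n(\Z)$]{The exact error exponent for counting in $\SL_n(\Z)$ at almost every base point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponent of the error term in the count of matrices $\gamma\in\SL_n(\Z)$ with $\|z^{-1}\gamma w\|\le T$, for almost every pair of base points $z,w$. For $n\ge4$ it equals $n(n-2)+\Theta$, where $\Theta$ is the supremum of the real parts of the zeros of the Riemann zeta function. The saving over the main term is therefore at least $T^{n-1-\epsilon}$, whereas the exponent saved in the bounds of Duke--Rudnick--Sarnak and Blomer--Lutsko stays bounded as $n$ grows. Square-root cancellation fails at every pair of base points, and the almost-everywhere exponent $n(n-2)+1/2$ is equivalent to the Riemann hypothesis. For $n=3$, the exponent also involves the archimedean Ramanujan exponent for $\SL_3(\Z)$. The proof extracts a secondary term from the degenerate Eisenstein series and bounds what is left by a maximal estimate.
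\end{abstract}
\maketitle

\section{Introduction}

Let $G=\SL_n(\R)$ and $\Gamma=\SL_n(\Z)$, and write $\|g\|=(\operatorname{tr}gg^{t})^{1/2}$. Given base points $z,w\in G$, we consider the counting function
$$N(T;z,w):=\#\{\gamma\in\Gamma\mid\|z^{-1}\gamma w\|\le T\}.$$
For $n=2$, estimating it is the hyperbolic circle problem for the modular group. For general $n$, we write
\begin{equation}\label{deferror}
N(T;z,w)=c_nT^{n(n-1)}+E(T;z,w),
\end{equation}
where
$$c_n=\frac{\pi^{n^2/2}}{\Gamma(\frac{n^2-n+2}{2})\Gamma(\frac n2)\zeta(2)\cdots\zeta(n)}.$$
The main term is the leading term of the volume of the ball $\{\|g\|\le T\}$, when $\Gamma\backslash G$ has volume one. Duke, Rudnick and Sarnak \cite{DRS} obtained this asymptotic formula with a saving of $1/(n+1)-\epsilon$ in the exponent, and Gorodnik, Nevo and Yehoshua \cite{GNY} improved the saving. The following theorem gives a saving that does not decay with the rank.

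\begin{theorem}[Blomer--Lutsko \cite{BL}]\label{thmBL}
For $n\ge3$ there are numbers $\delta_n\ge1$, tending to $1+1/\sqrt2$ as $n\to\infty$, such that
$$E(T;z,w)=O_{z,w,\epsilon}\bigl(T^{n(n-1)-\delta_n+\epsilon}\bigr).$$
\end{theorem}

For $n=2$, the error is conjectured to be $O(T^{1+\epsilon})$, essentially the square root of the main term (see \cite{PR}). Chatzakos and Dimakis \cite{CD} recently proved the corresponding conjecture for cocompact Fuchsian groups at almost every pair of base points, by means of maximal estimates. With Katsivelos \cite{CDK}, they used the same method to improve the error term in higher rank almost everywhere. As far as we know, the true exponent at typical base points has not been found for any $n\ge3$. In this paper we find it for all $n\ge3$.

\subsection{The almost-everywhere exponent}
Throughout, we put
$$m:=n(n-2),\qquad \Theta:=\sup\{\re\rho\mid\zeta(\rho)=0\}\in[1/2,1].$$
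The letter $\rho$ always denotes a nontrivial zero of $\zeta$, and ``almost every'' refers to Haar measure.

\begin{theorem}\label{thmmain}
Let $n\ge4$.
\begin{itemize}
\item[\textup{(a)}] For every $w\in G$ there is a set $B_w\subset G$ of full measure such that, for all $z\in B_w$ and $\epsilon>0$,
$$E(T;z,w)=O_{z,w,\epsilon}\bigl(T^{m+\Theta+\epsilon}\bigr).$$
\item[\textup{(b)}] There is a set $B\subset G$ of full measure such that, for all $z,w\in B$ and every zero $\rho$,
$$E(T;z,w)=\Omega_{\pm}\bigl(T^{m+\re\rho}\bigr).$$
\end{itemize}
In particular, for almost every pair $(z,w)$,
$$\limsup_{T\to\infty}\frac{\log|E(T;z,w)|}{\log T}=n(n-2)+\Theta.$$
\end{theorem}

\begin{corollary}
Fix $n\ge4$. The Riemann hypothesis is true if and only if there is a set of pairs $(z,w)$ of positive measure on which $E(T;z,w)=O_{z,w,\epsilon}(T^{m+1/2+\epsilon})$ for all $\epsilon>0$.
\end{corollary}

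\begin{remark}
Since $\Theta\le1$, part (a) gives the error term $O(T^{(n-1)^2+\epsilon})$ unconditionally. Thus $\delta_n$ can be replaced by $n-1$ in Theorem \ref{thmBL} for almost every $z$. The bound $\Theta\le7/8$ announced in \cite{OAI} improves this to $n-7/8$. None of our proofs uses that bound.
\end{remark}

\begin{remark}
Our upper bound does not apply to any specified pair of base points. In particular, we prove no new upper bound at $z=w=1$.
\end{remark}

For a lower bound, we can dispense with the exceptional set.

\begin{theorem}\label{thmall}
Let $n\ge4$. For all $z,w\in G$, we have $E(T;z,w)=\Omega_\pm(T^{m+1/2})$.
\end{theorem}

As $m+1/2>n(n-1)/2$, there is no pair of base points with square-root cancellation.

\subsection{The case $n=3$}
Here cusp forms can compete with the zeros of $\zeta$. Let $\vartheta_3$ be the supremum of $|\re\mu_j|$ over the spectral parameters $(\mu_1,\mu_2,\mu_3)$ of the Maa\ss{} cusp forms for $\SL_3(\Z)$. The Ramanujan conjecture predicts that $\vartheta_3=0$, and Kim and Sarnak \cite{KS} proved that $\vartheta_3\le5/14$.

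\begin{theorem}\label{thmthree}
Let $n=3$. For almost every pair $(z,w)$,
$$\limsup_{T\to\infty}\frac{\log|E(T;z,w)|}{\log T}=3+\max\{\Theta,3\vartheta_3\}.$$
\end{theorem}

In order to treat all ranks together, we set
$$\sigma_0:=m\quad\text{for }n\ge4,\qquad\sigma_0:=3+3\vartheta_3\quad\text{for }n=3.$$
In both cases, $m\le\sigma_0<m+n/2$.

\subsection{The secondary term}
The upper bounds come from a more precise asymptotic formula. For $\re s>n$, define the Epstein zeta function and the degenerate Eisenstein series by
$$Z(z,s):=\frac12\sum_{v\in\Z^n\setminus\{0\}}|vz|^{-s},\qquad\Eis(z,s):=\frac{Z(z,s)}{\zeta(s)},$$
where $v$ is a row vector. Both continue meromorphically to $\C$. Put
\begin{equation}\label{defPsi}
A(\xi):=\frac{\Gamma(\frac{\xi-1}{2})}{\Gamma(\frac{m+\xi}{2}+1)},\qquad
\Psi(\xi;z,w):=a_nA(\xi)\,\Eis(z,n-\xi)\,\Eis(w,\xi),
\end{equation}
with the constant $a_n>0$ of equation \eqref{residue}, and
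$$S(T;z,w):=\frac1{2\pi i}\int_{\re\xi=n/2}\Psi(\xi;z,w)\,T^{m+\xi}\,d\xi.$$

\begin{theorem}\label{thmsecondary}
Let $n\ge3$ and $w\in G$. For almost every $z$ and all $\epsilon>0$,
$$N(T;z,w)=c_nT^{n(n-1)}+S(T;z,w)+O_{z,w,\epsilon}(T^{\sigma_0+\epsilon}).$$
\end{theorem}

The same argument evaluates the second moment of the error in $z$.

\begin{theorem}\label{thmmoment}
Let $n\ge3$ and $w\in G$. There is a constant $C_w>0$ such that
$$\Bigl(\int_{\Gamma\backslash G}|E(T;z,w)|^2\,dz\Bigr)^{1/2}=C_wT^{m+n/2}+O_{w,\epsilon}(T^{\sigma_0+\epsilon}).$$
\end{theorem}

\begin{remark}
The $L^2$-norm of the error is thus larger than its typical value by a power of $T$. A maximal estimate over $\Gamma\backslash G$ for the whole error term can save at most $n/2$ in the exponent. This is why we remove $S$ first. Its $L^2$-mass escapes into the cusp, and at a fixed point we can estimate it by moving the contour.
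\end{remark}

\begin{remark}
Zeros of $\zeta$ govern other error terms through the poles of Eisenstein series. A classical example is Zagier's work on closed horocycles \cite{Zag}. To pass from such poles to an $\Omega$-result at almost every point, we use real analyticity in the base point, as in \cite[Theorem 6]{Vos}.
\end{remark}

\subsection{Structure}
Section \ref{secmax} gives the maximal estimate in an abstract form. In Section \ref{secupper}, we apply it to the spectral expansion of the counting function and prove Theorems \ref{thmsecondary}, \ref{thmmoment} and \ref{thmmain}(a). Theorems \ref{thmmain}(b), \ref{thmall} and \ref{thmthree} are proved in Section \ref{seclower}. From now on $n\ge3$, and all implied constants may depend on $n$.

\section{Maximal estimates}\label{secmax}

An $L^2$-bound for a supremum over the counting parameter yields a bound at almost every point. This principle was used for Euclidean lattices by Schmidt \cite{Sch}. In \cite{CD}, the supremum is controlled by a Sobolev inequality on each dyadic block of the spectrum, and \cite[\S2]{Vos} formulates that argument for continuous spectra as well. We use a version in which Mellin inversion takes the place of the Sobolev inequality.

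Fix a smooth function $\chi\ge0$, supported in $[-1,1]$, with $\int\chi=1$. Let $\widetilde\chi(v)=\int\chi(x)e^{vx}\,dx$, which is entire and decays rapidly in vertical strips. For a function $f$ on $(0,\infty)$ and $0<\delta\le1$, put
$$f_\delta(T):=\int f(Te^{\delta x})\chi(x)\,dx.$$
This operation sends $T^u$ to $\widetilde\chi(\delta u)T^u$.

Let $\mathcal X$ be a probability space and let $\sigma>0$. Suppose that we are given measurable functions $N(T,z)$, $Q(T,z)$ and $F(\tau,z)$, where $T>0$, $\tau\in\R$ and $z\in\mathcal X$, with the following properties.
\begin{itemize}
\item[(M1)] The function $N(T,z)$ is real and nondecreasing in $T$.
\item[(M2)] For all $z$, $T$ and $\delta$, writing $u=\sigma+i\tau$, we have
$$N_\delta(T,z)-Q_\delta(T,z)=\frac1{2\pi}\int_\R F(\tau,z)\,\widetilde\chi(\delta u)\,T^u\,\frac{d\tau}{u}.$$
\item[(M3)] The norms $\|F(\tau,\cdot)\|_{L^2(\mathcal X)}$ are bounded uniformly in $\tau$.
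\end{itemize}

\begin{proposition}\label{propmax}
For every $0<\eta\le1$ there is a function $H_\eta\in L^2(\mathcal X)$ such that, for all $z$, $T$ and $\delta$,
$$|N(T,z)-Q(T,z)|\le\sum_{\pm}|Q_\delta(Te^{\pm\delta},z)-Q(T,z)|+\delta^{-\eta}T^\sigma H_\eta(z).$$
\end{proposition}

\begin{proof}
On the line $\re u=\sigma$ we have $\widetilde\chi(\delta u)\ll\min\{1,|\delta u|^{-1}\}\le|\delta u|^{-\eta}$. Hence, by (M2),
$$\sup_{T>0}\ \sup_{0<\delta\le1}\ \delta^\eta T^{-\sigma}|N_\delta(T,z)-Q_\delta(T,z)|\ll\int_\R\frac{|F(\tau,z)|}{(1+|\tau|)^{1+\eta}}\,d\tau.$$
By Minkowski's inequality and (M3), the right-hand side belongs to $L^2(\mathcal X)$. By (M1), $N(T,z)$ lies between $N_\delta(Te^{-\delta},z)$ and $N_\delta(Te^{\delta},z)$. Therefore
$$|N(T,z)-Q(T,z)|\le\max_\pm|N_\delta(Te^{\pm\delta},z)-Q(T,z)|,$$
and the claim follows from the triangle inequality.
\end{proof}

\section{Upper bounds}\label{secupper}

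\subsection{Background theory}
Let $K=\mathrm{SO}(n)$, and normalise Haar measure so that $\Gamma\backslash G$ has volume one. Every $g\in\GL_n^+(\R)$ is uniquely a product $bk$, where $k\in K$ and $b$ is upper triangular with positive diagonal entries $b_{11},\dots,b_{nn}$. For $\mu\in\C^n$ with $\sum_j\mu_j=0$, set
$$\psi_\mu(g):=\prod_{j=1}^nb_{jj}^{\,\mu_j+(n+1)/2-j}.$$
The spherical transform of a bi-$K$-invariant function $f$ on $G$ is $\widehat f(\mu)=\int_Gf\psi_\mu\,dg$. It is symmetric in the coordinates of $\mu$.

We use Langlands' spectral decomposition of $L^2(\Gamma\backslash G/K)$; see \cite{Lan,MW95}. We write $\int\cdots d\varpi$ for the sum over the discrete spectrum together with the integrals over the families of Eisenstein series, taken modulo their functional equations. Then $a\mapsto\int a(\varpi)\varpi\,d\varpi$ is an isometry of $L^2$-spaces. Each $\varpi$ has a spectral parameter $\mu=\mu_\varpi$. For an integrable bi-$K$-invariant $f$, the operator with kernel $\sum_\gamma f(z^{-1}\gamma w)$ acts on the spectral side as multiplication by $\widehat f(\mu_\varpi)$. By unitarity,
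\begin{equation}\label{unitary}
|\re\mu_j|\le\frac{n-1}2,\qquad\text{and}\qquad-\overline\mu\text{ is a permutation of }\mu.
\end{equation}

The length of the last row of $g$ is $b_{nn}$. It follows that $\Eis(\cdot,s)$ has the parameter $\mu(s)$ given by
\begin{equation}\label{mus}
\mu_j(s)=\frac sn+j-\frac{n+1}2\quad(j<n),\qquad\mu_n(s)=\frac sn-s+\frac{n-1}2.
\end{equation}
The constant function has parameter $\mu(0)$.

\begin{lemma}\label{lemspec}
The spectrum is the union of three parts:
\begin{itemize}
\item[\textup{(i)}] the constant function;
\item[\textup{(ii)}] the family $\Eis(\cdot,n/2+it)$, $t\in\R$, with measure $\beta_n\,dt$ for a constant $\beta_n>0$;
\item[\textup{(iii)}] a remaining part $\mathcal S$, on which $|\re\mu_j|\le\sigma_0/n-(n-1)/2$ for all $j$.
\end{itemize}
For $n=3$, every element of $\mathcal S$ with $\re\mu\ne0$ is a cusp form.
\end{lemma}

\begin{proof}
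We identify $\Gamma\backslash G$ with $\R_{>0}\GL_n(\mathbb Q)\backslash\GL_n(\mathbb A)/\GL_n(\widehat\Z)$. By the theorem of M\oe glin and Waldspurger \cite{MW89}, every representation in the spectrum is unitarily induced from a product of Speh representations. These are attached to pairs $(\pi_i,d_i)$, where $\pi_i$ is a unitary cuspidal representation of $\GL_{r_i}$ and $\sum_ir_id_i=n$. In our case, each $\pi_i$ is unramified at the finite places and, up to the sign character, at infinity. The coordinates of $\mu$ are the archimedean parameters of the $\pi_i$, shifted by
$$\frac{d_i-1}2,\ \frac{d_i-3}2,\ \dots,\ \frac{1-d_i}2.$$

If $r_i=1$, then $\pi_i=|\cdot|^{it}$. The case $d_i=n$ gives (i). The case $d_i=n-1$ gives (ii), since the parabolic subgroups of types $(n-1,1)$ and $(1,n-1)$ are associate and contribute a single family. In the other cases with $r_i=1$, the real parts are at most $(n-3)/2$ in absolute value.

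If $r_i=2$, then $\pi_i$ is tempered at infinity, because $\SL_2(\Z)$ has no exceptional eigenvalues \cite[Theorem 11.4]{Iwa}. The real parts are then at most $(\lfloor n/2\rfloor-1)/2\le(n-3)/2$.

If $r_i\ge3$, then the archimedean component of $\pi_i$ is unitary and generic, so its parameters have real parts in $(-1/2,1/2)$; see \cite[Appendix]{RS}. For $n\ge4$, this gives the bound $\lfloor n/3\rfloor/2\le(n-3)/2$. For $n=3$, we have a cusp form, and the bound is $\vartheta_3$.

Finally, $\sigma_0/n-(n-1)/2$ equals $(n-3)/2$ for $n\ge4$ and $\vartheta_3$ for $n=3$.
\end{proof}

We also need the upper bound in the local Weyl law, which is standard (compare \cite{DKV}).

\begin{lemma}\label{lemweyl}
Let $t\in\R^n$ with $\sum_jt_j=0$. Locally uniformly in $w$, we have
$$\int_{|\im\mu_\varpi-t|\le1}|\varpi(w)|^2\,d\varpi\ll(1+|t|)^{n(n-1)/2}.$$
\end{lemma}

\begin{proof}
Let $\phi$ be the Laplace transform of a smooth probability density on $\{x\in\R^n\mid\sum x_j=0\}$. Taking the support of the density close to $0$, we may assume that $|\phi(\lambda)|\le2$ for $|\re\lambda|\le n^2$, and that $|\phi(\lambda)-1|\le3^{-n!}/2$ for $|\lambda|\le n^2+1$. Put
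$$h(\mu):=1-\prod_{p\in S_n}\bigl(1-\phi(p\mu-it)\bigr).$$
Then $|h(\mu_\varpi)|\ge1/2$ in the range of integration.

The function $h$ is a symmetric Paley--Wiener function, of exponential type bounded independently of $t$. By the spherical Paley--Wiener theorem \cite[Chapter IV, \S7]{Hel}, we have $h=\widehat f$, where $f$ is smooth and supported in a compact set independent of $t$. For real $t'$, we have $h(it')\ll\sum_p|\phi(i(pt'-t))|$, and the Plancherel density is $O((1+|t'|)^{n(n-1)/2})$. Hence $\|f\|_2^2\ll(1+|t|)^{n(n-1)/2}$.

The number of $\gamma$ with $f(z^{-1}\gamma w)\ne0$ is bounded, uniformly in $z$ and locally uniformly in $w$. By Parseval, Cauchy--Schwarz and unfolding,
$$\int|h(\mu_\varpi)|^2|\varpi(w)|^2\,d\varpi=\int_{\Gamma\backslash G}\Bigl|\sum_\gamma f(z^{-1}\gamma w)\Bigr|^2dz\ll\|f\|_2^2.\qedhere$$
\end{proof}

Finally, we recall the analytic properties of the Epstein zeta function (see \cite{Ter}). Its only pole is a simple one at $s=n$. The completion $Z^*(z,s)=\pi^{-s/2}\Gamma(s/2)Z(z,s)$ satisfies
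\begin{equation}\label{feq}
Z^*(z,s)=Z^*\bigl((z^{t})^{-1},n-s\bigr).
\end{equation}
For $s\ne n$, the function $Z(z,s)$ and its $s$-derivatives are real analytic in $z$. The Phragm\'en--Lindel\"of principle gives $Z(z,s)\ll_{z,\epsilon}|\im s|^{(n-\re s)/2+\epsilon}$ for $0\le\re s\le n$ and $|\im s|\ge1$.

By Stirling's formula, $A(\xi)\ll|\im\xi|^{-(m+3)/2}$. Since $m+3-n\ge3$, we deduce that
\begin{equation}\label{Psibound}
\Psi(\xi;z,w)\ll_{z,w,\epsilon}\frac{|\im\xi|^{-3/2+\epsilon}}{|\zeta(\xi)|}\qquad(0<\re\xi\le n/2,\ |\im\xi|\ge1).
\end{equation}
In particular, the integral defining $S$ converges absolutely. The pole of $A$ at $\xi=1$ is cancelled by the zero of $1/\zeta$. Thus every pole of $\Psi$ in $0<\re\xi\le n/2$ is a zero $\rho$, and
\begin{equation}\label{polecrit}
\rho\text{ is a pole of }\Psi(\,\cdot\,;z,w)\quad\text{if}\quad Z(z,n-\rho)Z(w,\rho)\ne0.
\end{equation}

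\subsection{The associated Dirichlet series}
For $\re u>n(n-1)$, define
$$D(u;z,w):=\sum_{\gamma\in\Gamma}\|z^{-1}\gamma w\|^{-u}.$$
The spherical transform of $\|g\|^{-u}$ reduces to the classical gamma integral over positive definite matrices.

\begin{lemma}\label{lemgamma}
There is a constant $\kappa>0$ such that, for $\re u>n(n-1)$ and $\mu$ as in \eqref{unitary}, the spherical transform of $\|g\|^{-u}$ is
$$M(u,\mu):=\frac{\kappa}{\Gamma(u/2)}\prod_{j=1}^n\Gamma\Bigl(\frac u{2n}-\frac{n-1}4+\frac{\mu_j}2\Bigr).$$
\end{lemma}

\begin{proof}
We integrate $e^{-\|X\|^2}(\det X)^{u/n}\psi_\mu(X)$ over $\GL_n^+(\R)$ in two ways. In the coordinates $X=bk$, Haar measure is
$$\prod_jb_{jj}^{\,j-n}\frac{db_{jj}}{b_{jj}}\prod_{i<j}db_{ij}\,dk.$$
The integral therefore converges absolutely, and it is a constant multiple of
$$\prod_{j=1}^n\int_0^\infty e^{-x^2}x^{u/n-(n-1)/2+\mu_j}\,\frac{dx}x.$$
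Alternatively, write $X=rg$ with $r>0$ and $g\in G$. Since $\psi_\mu(rg)=\psi_\mu(g)$, the integral over $r$ produces the factor $\frac12\Gamma(u/2)\|g\|^{-u}$. Comparing the two evaluations proves the lemma.
\end{proof}

We use the same formula to define $M(u,\mu)$ for all $u$. The next lemma supplies condition (M3). What matters is that its first bound does not grow with $\tau$.

\begin{lemma}\label{lemmean}
Fix $\sigma$ with either $\sigma_0<\sigma<m+n/2$ or $\sigma>n(n-1)$, and let $u=\sigma+i\tau$. There is a constant $C$ such that, locally uniformly in $z$ and $w$,
\begin{align}
\int|M(u,\mu_\varpi)|^2|\varpi(w)|^2\,d\varpi&\ll_\sigma1,\label{meansq}\\
\int|M(u,\mu_\varpi)\,\varpi(z)\,\varpi(w)|\,d\varpi&\ll_\sigma(1+|\tau|)^C.\label{crude}
\end{align}
\end{lemma}

\begin{proof}
Put $a=\sigma/n-(n-1)/2>0$, $t=\im\mu$ and $y_j=\tau/n+t_j$, so that $\sum_jy_j=\tau$. The gamma factors in the numerator of $M$ have arguments $(a+\re\mu_j+iy_j)/2$.

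These arguments stay at a positive distance from the poles. This is clear if $\sigma>n(n-1)$. In the other range, it follows on $\mathcal S$ from Lemma \ref{lemspec}. On parts (i) and (ii), it holds because $2\re\mu_j\in\Z$ while $n-3<2a<n-2$.

Stirling's formula bounds the square of the $j$-th factor by a constant times $(1+|y_j|)^{a+\re\mu_j-1}e^{-\pi|y_j|/2}$. By the symmetry in \eqref{unitary}, we have $\prod_j(1+|y_j|)^{\re\mu_j}=1$. Hence
\begin{equation}\label{stirling}
|M(u,\mu)|^2\ll(1+|\tau|)^{1-\sigma}e^{-\pi Y}\prod_{j=1}^n(1+|y_j|)^{a-1},
\end{equation}
where $Y:=\frac12\bigl(\sum_j|y_j|-|\tau|\bigr)\ge0$. Since $2Y\ge\sum_j|t_j|-2|\tau|$, the estimate \eqref{crude} follows from Lemma \ref{lemweyl} and Cauchy--Schwarz.

For \eqref{meansq}, we may assume that $\tau\ge0$. The right-hand side of \eqref{stirling} changes by a bounded factor when $t$ moves by $O(1)$. By Lemma \ref{lemweyl}, it is enough to bound
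$$(1+\tau)^{1-\sigma}\int_{\sum y_j=\tau}e^{-\pi Y}(1+|t|)^{n(n-1)/2}\prod_{j=1}^n(1+|y_j|)^{a-1}\,dy.$$
By symmetry, we may restrict to the region where $y_n$ is the largest coordinate, so that $y_n\ge\tau/n$. For every $j$ we have $|y_j|\le\tau+Y$. It follows that
$$(1+y_n)^{a-1}(1+|t|)^{n(n-1)/2}\ll(1+\tau)^{a-1+n(n-1)/2}e^{Y}$$
and
$$e^{-Y}\ll\prod_{j<n}\exp\Bigl(-\frac{|y_j|}{n(1+\tau)}\Bigr).$$
As $a>0$, the integral over each of $y_1,\dots,y_{n-1}$ now contributes $O((1+\tau)^a)$. The total exponent of $1+\tau$ is
$$-\sigma+na+\frac{n(n-1)}2=0.\qedhere$$
\end{proof}

For $\re u>n(n-1)$ and all $z,w$, we have the expansion
\begin{equation}\label{pretrace}
D(u;z,w)=\int M(u,\mu_\varpi)\,\varpi(z)\overline{\varpi(w)}\,d\varpi.
\end{equation}
Indeed, $\|g\|^{-u}$ is integrable, so by Lemma \ref{lemgamma} the two sides are kernels of the same operator. Both are continuous in $(z,w)$. For the right-hand side, this follows from the locally uniform convergence given by \eqref{stirling} and Lemma \ref{lemweyl}.

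Next, we locate the poles of $M(u,\mu)$ on each part of the spectrum. On $\mathcal S$, there are none with $\re u>\sigma_0$. For the other two parts, equation \eqref{mus} gives
\begin{equation}\label{Mdeg}
M(u,\mu(s))=\frac{\kappa}{\Gamma(u/2)}\,\Gamma\Bigl(\frac{\nu-s}2\Bigr)\prod_{j=1}^{n-1}\Gamma\Bigl(\frac{\nu-j}2\Bigr),\qquad\nu=\frac{u+s}n.
\end{equation}
Suppose that $s=0$ or $\re s=n/2$. If $\re u>m$, then $\re\nu>n-2$ and $\re(\nu-s)>0$. The only pole in this half-plane is therefore the simple one at $\nu=n-1$, that is, at $u=n(n-1)-s$.

For $s=0$, the function $M(u,\mu(0))/u$ is the Mellin transform of the volume of the ball, so its residue at $u=n(n-1)$ is $c_n$. For $s=n-\xi$ with $\re\xi=n/2$, the pole is at $u=m+\xi$, and
\begin{equation}\label{residue}
2\pi\beta_n\operatorname*{Res}_{u=m+\xi}\frac{M(u,\mu(n-\xi))}u=a_nA(\xi),\qquad a_n:=2\pi\beta_n\,n\kappa\prod_{j=1}^{n-2}\Gamma(j/2).
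\end{equation}

\subsection{Proof of Theorems \ref{thmsecondary} and \ref{thmmoment}}
Fix $w$, and fix $\sigma$ with $\sigma_0<\sigma<m+n/2$. Mellin inversion gives
$$N_\delta(T;z,w)=\frac1{2\pi i}\int_{\re u=n^2}D(u;z,w)\,\widetilde\chi(\delta u)\,T^u\,\frac{du}u.$$
We insert \eqref{pretrace} and interchange the integrals, which is allowed by \eqref{crude}. For each fixed $\varpi$, the function $M(u,\mu_\varpi)$ grows at most polynomially in vertical strips, so we may move the contour to $\re u=\sigma$. By \eqref{crude}, we can then interchange the integrals again.

On the line $\re\xi=n/2$ we have $\overline{\Eis(w,n-\xi)}=\Eis(w,\xi)$. By \eqref{residue}, the residues therefore add up to $Q_\delta(T,z)$, where
$$Q(T,z):=c_nT^{n(n-1)}+S(T;z,w).$$
Thus (M2) holds on $\mathcal X=\Gamma\backslash G$, with
$$F(\tau,z):=\int M(\sigma+i\tau,\mu_\varpi)\,\varpi(z)\overline{\varpi(w)}\,d\varpi.$$
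Condition (M1) is clear, and (M3) follows from \eqref{meansq} and Parseval.

It remains to estimate the effect of smoothing on $Q$. For $|x|\le2$ and $\re\xi=n/2$, we have $e^{x(m+\xi)}-1\ll|x\xi|^{1/4}$. By \eqref{Psibound}, for $T\ge1$,
\begin{equation}\label{holder}
Q_\delta(Te^{\pm\delta},z)-Q(T,z)\ll_{z,w}\delta^{1/4}T^{n(n-1)}.
\end{equation}
On the same line, $A(\xi)\Eis(w,\xi)\ll_w|\xi|^{-2}$. By Parseval, the bound \eqref{holder} therefore also holds for the norm in $L^2(\Gamma\backslash G)$.

We apply Proposition \ref{propmax} with $\delta=T^{-4n}$ and obtain
\begin{equation}\label{conclusion}
E(T;z,w)-S(T;z,w)\ll T^m+T^{\sigma+4n\eta}.
\end{equation}
This holds at every $z$ with $H_\eta(z)<\infty$, with a constant depending on $z$, and it also holds for the $L^2$-norm. Letting $\sigma\downarrow\sigma_0$ and $\eta\downarrow0$ along sequences proves Theorem \ref{thmsecondary}.

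By Parseval, $\|S(T;\cdot,w)\|_2=C_wT^{m+n/2}$, where
$$C_w^2=\frac{a_n^2}{4\pi^2\beta_n}\int_\R\bigl|A(\tfrac n2+it)\,\Eis(w,\tfrac n2+it)\bigr|^2dt\in(0,\infty).$$
Together with the $L^2$-form of \eqref{conclusion}, this proves Theorem \ref{thmmoment}.

\subsection{Proof of Theorem \ref{thmmain}(a)}
Let $0<\epsilon<1/2$. For $\re\xi\ge\Theta+\epsilon$ and $|\im\xi|\ge1$, we have $1/\zeta(\xi)\ll_\epsilon|\im\xi|^{1/4}$. This is trivial if $\Theta=1$. Otherwise it is Littlewood's bound \cite[\S14.2]{Tit}, whose proof applies with $\Theta$ in place of $1/2$.

By \eqref{Psibound}, we can move the contour in the definition of $S$ to $\re\xi=\Theta+\epsilon$, and no poles are crossed. Hence, for all $z$ and $w$,
$$S(T;z,w)\ll_{z,w,\epsilon}T^{m+\Theta+\epsilon}.$$
By Theorem \ref{thmsecondary}, for every $w$, almost every $z$ and all $\epsilon>0$,
\begin{equation}\label{upper}
E(T;z,w)\ll_{z,w,\epsilon}T^{\max\{m+\Theta,\,\sigma_0\}+\epsilon}.
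\end{equation}
For $n\ge4$ we have $\sigma_0=m$, and this is the required bound.

\section{Lower bounds}\label{seclower}

\subsection{The Mellin transform of the error term}
Since $\|g\|>1$ on $G$, for $\re u>n(n-1)$ we have
$$\widetilde E(u):=\int_1^\infty E(T;z,w)T^{-u-1}\,dT=\frac{D(u;z,w)}u-\frac{c_n}{u-n(n-1)}.$$

\begin{proposition}\label{propcont}
For all $z,w\in G$, the function $\widetilde E$ continues meromorphically to $\re u>m$, and it has no poles with $\re u\ge m+n/2$. In the strip $m<\re u<m+n/2$, the difference
$$\widetilde E(u)-\Psi(u-m;z,w)$$
is holomorphic if $n\ge4$. If $n=3$, it has the same principal parts as
\begin{equation}\label{cuspsum}
\frac1u\sum_{\varpi\text{ cuspidal}}M(u,\mu_\varpi)\,\varpi(z)\overline{\varpi(w)}.
\end{equation}
\end{proposition}

\begin{proof}
Split \eqref{pretrace} as $D_0+D_1+D_2$, according to the three parts in Lemma \ref{lemspec}. For $u$ in a compact subset of $\re u>m$, the bound \eqref{stirling} holds uniformly whenever the arguments of the gamma factors stay away from the poles. This gives locally uniform convergence of the integrals below.

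The function $D_0(u)/u-c_n/(u-n(n-1))$ is holomorphic for $\re u>m$, and $D_2$ is holomorphic for $\re u>\sigma_0$. Suppose that $n=3$. The Eisenstein series in $\mathcal S$ are tempered, so their contribution is holomorphic for $\re u>3$. By \eqref{unitary}, a nontempered cusp form has a parameter $(x+iy,-x+iy,-2iy)$ with $x>0$, and its only pole in $\re u>3$ is at $u=3+3x-3iy$. Only finitely many cusp forms have $y$ in a given bounded set. Thus \eqref{cuspsum} is meromorphic for $\re u>3$.

It remains to continue
$$D_1(u)=\frac{\beta_n}i\int_{\re s=n/2}M(u,\mu(s))\,\Eis(z,s)\,\Eis(w,n-s)\,ds.$$
Within $\re u>m$, this integral is holomorphic on each side of the line $\re u=m+n/2$. As $u$ crosses that line from right to left, the simple pole $s=n(n-1)-u$ of the integrand crosses the contour from left to right. By \eqref{Mdeg}, the integrand has no other singularity nearby.

Indenting the contour locally, we see that $D_1$ continues holomorphically across the line. On the left of the line, the continuation equals the same integral plus $2\pi\beta_n$ times the residue in $s$. The singular gamma factor depends only on $u+s$, so the residues in $s$ and in $u$ agree. By \eqref{residue}, the added term is $u\Psi(u-m;z,w)$. This completes the proof.
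\end{proof}

\begin{lemma}\label{lemlandau}
Let $n\ge4$. If $\rho$ is a pole of $\Psi(\,\cdot\,;z,w)$, then $E(T;z,w)=\Omega_\pm(T^{m+\re\rho})$.
\end{lemma}

\begin{proof}
By Proposition \ref{propcont}, $\widetilde E$ has a pole at $m+\rho$ and no real pole in $\re u>m$. Put $\alpha=m+\re\rho$, and suppose that the conclusion fails for one of the signs. Then, for every $c>0$, the function $f(T)=cT^\alpha\mp E(T;z,w)$ is nonnegative for large $T$.

Its Mellin transform $\widetilde f(u)=c/(u-\alpha)\mp\widetilde E(u)$ has no real singularity to the right of $\alpha$. By Landau's theorem \cite[Lemma 15.1]{MV}, the integral defining $\widetilde f$ converges for $\re u>\alpha$. Hence, as $x\downarrow0$,
$$|\widetilde f(m+\rho+x)|\le\widetilde f(\alpha+x)+O(1)=\frac cx+O(1).$$
Since $c$ is arbitrary, $x\widetilde E(m+\rho+x)\to0$. This is impossible at a pole.
\end{proof}

\subsection{Proof of Theorem \ref{thmmain}(b)}
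We first check that the Epstein zeta functions have no common nonreal zero.

\begin{lemma}\label{lemnonzero}
If $s\notin\R$, then $Z(z,s)\ne0$ for almost every $z\in G$.
\end{lemma}

\begin{proof}
By real analyticity, it is enough to show that $Z(\cdot,s)$ does not vanish identically. For $x_1,\dots,x_k>0$, let $Z_k^*(x_1,\dots,x_k;s)$ be the completed Epstein zeta function of the lattice $x_1\Z\oplus\dots\oplus x_k\Z$. With $\theta(r)=\sum_{l\in\Z}e^{-\pi l^2r}$, for $\re s>k$ we have
$$Z_k^*(x_1,\dots,x_k;s)=\frac12\int_0^\infty\Bigl(\prod_{j=1}^k\theta(x_j^2r)-1\Bigr)r^{s/2}\,\frac{dr}r.$$
In particular, $Z_1^*(x;s)=\zeta^*(s)x^{-s}$, where $\zeta^*(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$.

For $k\ge2$, write $\theta_1=\theta(x_1^2r)$ and $\theta_2=\prod_{j\ge2}\theta(x_j^2r)$. Then
$$\theta_1\theta_2-1=(\theta_1-1)+\frac{\theta_2-1}{x_1\sqrt r}+\Bigl(\theta_1-\frac1{x_1\sqrt r}\Bigr)(\theta_2-1).$$
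By the theta transformation formula, the last term contributes an entire function of $s$ that decays faster than any power of $x_1$ as $x_1\to0$. For nonreal $s$, analytic continuation therefore gives
$$Z_k^*(x_1,\dots,x_k;s)=\zeta^*(s)x_1^{-s}+x_1^{-1}Z_{k-1}^*(x_2,\dots,x_k;s-1)+O(x_1^{L})$$
for every $L$. Thus, if $Z_k^*(\cdot\,;s)$ vanishes identically, then $\zeta^*(s)=0$ and $Z_{k-1}^*(\cdot\,;s-1)$ vanishes identically.

Suppose that $Z(\cdot,s)$ vanishes on $G$. By homogeneity, so does $Z_n^*(\cdot\,;s)$. Applying the last observation twice, we get $\zeta^*(s)=\zeta^*(s-1)=0$. This is impossible, since all zeros of $\zeta^*$ lie in $0<\re s<1$.
\end{proof}

Let $B$ be the set of $z\in G$ such that $Z(z,\rho)Z(z,n-\rho)\ne0$ for every $\rho$. There are countably many zeros, so $B$ has full measure by Lemma \ref{lemnonzero}. For $z,w\in B$, every $\rho$ is a pole of $\Psi$ by \eqref{polecrit}, and Lemma \ref{lemlandau} proves part (b). The last assertion of Theorem \ref{thmmain} follows from parts (a) and (b) and Fubini's theorem.

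\subsection{Proof of Theorem \ref{thmall}}
We show that two fixed Epstein zeta functions have too few zeros to cancel all the critical zeros of $\zeta$.

\begin{lemma}\label{lemzeros}
For every $z\in G$ and $H\ge1$, the function $Z(z,s)$ has $O_z(H)$ zeros with $\re s=n-1/2$ and $|\im s|\le H$.
\end{lemma}

\begin{proof}
Choose $r_0>0$ smaller than the length of every nonzero vector in $\Z^nz$, and let $\omega$ be the volume of the unit ball. Put $P(r)=0$ for $r<r_0$, and
$$P(r)=\frac12\bigl(\#\{v\in\Z^n\setminus\{0\}\mid|vz|\le r\}-\omega r^n\bigr)\qquad(r\ge r_0).$$
Landau's estimate for ellipsoids \cite{Lnd} gives $P(r)\ll r^{n-2+2/(n+1)}\ll r^{n-3/2}$. For $\re s>n-3/2$, we therefore have
$$Z(z,s)=\frac{\omega s\,r_0^{n-s}}{2(s-n)}+s\widetilde P(s),\qquad\widetilde P(s):=\int_0^\infty P(r)r^{-s-1}\,dr.$$
Fix $L>n+1$ so large that $|Z(z,L+it)|\gg1$ uniformly in $t$. This is possible because the shortest vectors dominate the series for large $L$.

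We may assume that $H$ is large. The function $\Delta(r)=P(re^{1/H})-P(r)$ has Mellin transform $(e^{s/H}-1)\widetilde P(s)$ and vanishes for $r<r_0/2$. The total variation of $P$ on $[R,4R]$ is $O(R^n)$, so
$$\int_R^{2R}\Delta(r)^2\,\frac{dr}r\ll R^{n-3/2}\int_R^{2R}|\Delta(r)|\,\frac{dr}r\ll\frac{R^{2n-3/2}}H.$$
Summing over dyadic $R$, we find that $\int_0^\infty\Delta(r)^2r^{-2x-1}\,dr\ll1/H$, uniformly for $n-2/3\le x\le2L$. For $s=x+it$ with $|t|\le H$, we have $|e^{s/H}-1|\gg|s|/H$. Plancherel's theorem now gives
\begin{equation}\label{Zmean}
\int_{1\le|t|\le H}|Z(z,x+it)|^2\,dt\ll H\qquad(n-2/3\le x\le2L).
\end{equation}

For $|t|\ge L+1$, apply Jensen's formula to the disc with centre $L+it$ and radius $L-n+2/3$. A zero $n-1/2+it'$ with $|t'-t|\le1/10$ lies within distance $L-n+3/5$ of the centre. The number of such zeros is therefore
$$\ll1+\int_0^{2\pi}\bigl|Z\bigl(z,L+it+(L-n+\tfrac23)e^{i\varphi}\bigr)\bigr|^2\,d\varphi.$$
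We finish by integrating over $t$ and using \eqref{Zmean} with $2H$ in place of $H$.
\end{proof}

Fix $z,w\in G$. By Selberg's theorem \cite[Chapter X]{Tit}, there are $\gg H\log H$ distinct zeros $\rho$ with $\re\rho=1/2$ and $|\im\rho|\le H$, for large $H$. By \eqref{feq}, $Z(w,\rho)$ vanishes only if $Z((w^{t})^{-1},n-\rho)$ does. By Lemma \ref{lemzeros}, the product $Z(z,n-\rho)Z(w,\rho)$ vanishes for only $O_{z,w}(H)$ of these zeros. Hence, by \eqref{polecrit}, $\Psi$ has a pole on the line $\re\xi=1/2$. Theorem \ref{thmall} follows from Lemma \ref{lemlandau}.

\subsection{Proof of Theorem \ref{thmthree}}
The upper bound is \eqref{upper}. For the lower bound, let $u_0$ be either a point $3+\rho$ or the pole $3+3x-3iy$ attached to a nontempered cusp form. There are countably many such points, and the supremum of their real parts is $3+\max\{\Theta,3\vartheta_3\}$.

By Proposition \ref{propcont}, the principal part of $\widetilde E$ at $u_0$ is the sum of that of $\Psi(u-3;z,w)$ and that of \eqref{cuspsum}. Regard their coefficients as functions of $(z,w)$. If $u_0=3+\rho$, the first principal part is not identically zero, by Lemma \ref{lemnonzero} and \eqref{polecrit}. If $u_0$ is attached to a cusp form, the second is not identically zero. Indeed, the residue is a combination, with nonzero coefficients, of finitely many of the linearly independent functions $\varpi(z)\overline{\varpi(w)}$.

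The two principal parts cannot cancel identically. As functions of $z$, the coefficients of the second are cusp forms. Those of the first are combinations of $s$-derivatives of $\Eis(z,s)$, which are orthogonal to all cusp forms.

By real analyticity, for almost every $(z,w)$, every one of the points $u_0$ is a pole of $\widetilde E$. If $E(T;z,w)=O(T^\alpha)$, then $\widetilde E$ is holomorphic for $\re u>\alpha$. For these pairs, we must therefore have $\alpha\ge3+\max\{\Theta,3\vartheta_3\}$. This proves Theorem \ref{thmthree}.

\end{document}
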